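\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Theo}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newtheorem{Problem}{Problem}
\newcommand{\rg}{\mathrm{rg}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\tX}{\widetilde{X}}
\begin{document}
\title{A $p$-group measure equivalent to a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For every prime $p$, every $d\geq 2$ and every $\epsilon>0$ we construct a
residually finite $p$-group on $d$ generators whose action on its profinite
completion is treeable, of cost at least $d-\epsilon$. This torsion group is
measure equivalent to a non-abelian free group. Its rank gradient is at least
$d-1-\epsilon$, and each of its infinite finitely generated subgroups has
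positive rank gradient. The proof uses complex-valued cocycles on
$2$-complexes which serve as Morse functions in all directions at once.
\end{abstract}
\maketitle
MSC-Index: 20F50, 20F65, 20E26, 37A20

\section{Introduction and results}

Since Golod's answer to the Burnside problem it has been known that a finitely
generated $p$-group, that is, a group in which all element orders are powers
of $p$, can be infinite. One may then ask how closely such a group can
resemble a free group. A natural measure is Lackenby's rank gradient
\cite{Lack},
\[
\rg(\Gamma)=\inf_{(\Gamma:N)<\infty}\frac{d(N)-1}{(\Gamma:N)},
\]
where $d(N)$ is the minimal number of generators. Among residually finite
groups on $d$ generators only the free group has rank gradient $d-1$.
Schlage-Puchta \cite{SP} constructed residually finite $p$-groups on $d$
generators with $\rg(\Gamma)\geq d-1-\epsilon$, and Osin \cite{Osin}
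independently found $p$-groups of positive rank gradient. L\"uck and Osin
\cite{LO} obtained the same lower bound for the first $\ell^2$-Betti number
$b_1^{(2)}(\Gamma)$, which is at most $\rg(\Gamma)$. Pappas \cite{Pappas}
realized every positive number as the mod-$p$ homology gradient of a
$p$-group, and Kionke and Schesler \cite{KS} constructed hereditarily
just-infinite torsion groups with $b_1^{(2)}>d-1-\epsilon$.

These theorems say that a numerical invariant of a torsion group can be close
to that of a free group. We show that a $p$-group can be free in the sense of
measured group theory. The lower bounds for $\rg$ and $b_1^{(2)}$ are then
consequences of this structure.

Let $\Gamma$ be finitely generated and residually $p$, and let $\hG$ be its
pro-$p$ completion with the Haar probability measure. An \emph{arrow} is a
pair $(\omega,g)\in\hG\times\Gamma$, viewed as an edge from $\omega$ to
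$\omega g$ with label $g$. We write $|\cdot|$ for the product of Haar measure
and counting measure. A \emph{treeing} of $\Gamma$ is a measurable set of
arrows which turns almost every coset $\omega\Gamma$ into a tree. If $\Gamma$
is free on $x_1,\dots,x_d$, then the arrows $(\omega,x_i)$ form a treeing.
Recall also that two groups are \emph{measure equivalent} if they have
commuting free measure preserving actions on a non-zero standard measure
space, each with a fundamental domain of finite measure.

\begin{Theo}
\label{thm:main}
Let $p$ be a prime, $d\geq 2$, $0<\epsilon<1$, and let $Q$ be any
$d$-generated $p$-group. There is a residually finite $p$-group
$\Gamma=\langle x_1,\dots,x_d\rangle$ which maps onto $Q$ and has the
following properties.
\begin{enumerate}
\item $\Gamma$ has a treeing which contains all arrows $(\omega,x_i)$ outside
a set of measure at most $\epsilon$.
\item $\Gamma$ is measure equivalent to the free group $F_2$, and
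\[
\rg(\Gamma)=b_1^{(2)}(\Gamma)\geq d-1-\epsilon.
\]
\item Every infinite finitely generated subgroup $H$ of $\Gamma$ is measure
equivalent to $F_2$ and satisfies $\rg(H)=b_1^{(2)}(H)>0$.
\end{enumerate}
\end{Theo}

Gaboriau and Lyons \cite{GL} proved that every non-amenable group has a free
action whose orbit relation \emph{contains} that of a free action of $F_2$.
Being measure equivalent to $F_2$ is much more restrictive. The known examples
include free products of amenable groups, surface groups, elementarily free
groups, and amalgams along measure free factors; see
\cite{Gab3,BTW,Alonso,CGMT}. To our knowledge no torsion group was known to
have this property. Since the Haagerup property and weak amenability are
invariant under measure equivalence \cite{Jol}, and $F_2$ has both, we also
obtain the following.

\begin{Cor}
There is a finitely generated, residually finite, non-amenable $p$-group which
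has the Haagerup property and is weakly amenable.
\end{Cor}

The proof rests on a class of $2$-complexes. By a cell we always mean a
$2$-cell, attached along a closed edge path. A \emph{corner} of a path or cell
is one of its passages through a vertex. A corner at $v$ joins two half-edges
at $v$, so any set of corners at $v$ is a graph on these half-edges, possibly
with loops and multiple edges. We identify $\C$ with $\mathbb{R}^2$ and write
$(a|b)$ for the scalar product.

Let $X$ be a finite connected $2$-complex and $\phi$ a cellular $1$-cocycle on
$X$ with values in $\C$. On the universal cover $\tX$ we have $\phi=df$ for a
function $f$ on the vertices. For a unit vector $n$, a corner of a cell is an
\emph{$n$-top} if, on a lift of the cell, the \emph{height} $(f|n)$ is maximal
at that corner. We call $\phi$ a \emph{saddle cocycle} if for every vertex $v$
of $X$ and every $n$ the $n$-tops at $v$ belong to distinct cells and form a
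forest.

Let $F$ be free on $x_1,\dots,x_d$. An \emph{open} subgroup will always mean a
normal subgroup of $p$-power index. We call a quotient $\Gamma$ of $F$
\emph{admissible} if it is hyperbolic and there are an open subgroup $N$ and a
finite complex $X$ with a saddle cocycle such that the $1$-skeleta of $X$ and
$\tX$ are the Cayley graphs of $\Gamma/N$ and $\Gamma$. Then $\pi_1X=N$. The
group $F$ is admissible, with $X$ a wedge of circles. The main work goes into
showing that this class is stable under imposing power relations.

\begin{Theo}
\label{thm:step}
Admissible groups are residually $p$. If $\Gamma$ is admissible and $E$ is an
infinite maximal virtually cyclic subgroup, then
\[
\Gamma_M=\Gamma/\langle\!\langle E\cap M\rangle\!\rangle
\]
is admissible for every sufficiently small open subgroup $M$ of $\Gamma$.
\end{Theo}

To pass to a limit we need treeings which change little in such a step. A set
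of arrows is \emph{defined modulo $M$} if it is the preimage of a finite subset
of $(\Gamma/M)\times\Gamma$. Every compact open subset of $\hG\times\Gamma$ is
defined modulo all small $M$, and then determines a family of arrows of
$\Gamma_M$.

\begin{Prop}
\label{prop:transfer}
Let $\Gamma$ and $E$ be as in Theorem~\ref{thm:step}, let $A$ be a compact
open subset of an open treeing of $\Gamma$, and let $\delta>0$. For every
sufficiently small $M$ there is a set $A'\subseteq A$, defined modulo $M$,
with $|A\setminus A'|<\delta$, whose arrows remain distinct in $\Gamma_M$ and
lie in an open treeing of $\Gamma_M$.
\end{Prop}

Removing a cell through its highest edge is an idea from Brown \cite{Brown}
and from the Morse theory of Bestvina and Brady \cite{BB}. The closest
application known to us is that of Poulin and Wr\'obel \cite{PW}, who use
integer heights to compute the cost of one-relator groups by graphings of
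nearly minimal cost. Having a whole circle of heights is what allows us to
reach a tree. Here we combine one-ended forests, used for planar complexes in
\cite{CGMT}, with a replacement of half-planes by large discs in the spirit of
Bieri and Strebel \cite{BS}. Proposition~\ref{prop:transfer} is modelled on
Gaboriau's measure free factors \cite{Gab3}, and the scheme of adding powers
while retaining finite quotients follows \cite{Osin,LO}.

\section{Proof of Theorem 2}

Let $\phi$ be a saddle cocycle on $X$, and put $N=\pi_1X$. Call a corner an
\emph{$(n,\eta)$-top} if its height is within $\eta$ of the maximum on its
cell. Since the circle is compact and there are finitely many corners, there
is $\eta>0$ such that for all $v$ and $n$ even the $(n,\eta)$-tops at $v$
belong to distinct cells and form a forest. Hence the saddle condition is
open. It is also preserved by scaling and by passing to finite covers. As
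rational cocycles are dense, we assume in the following lemmas that $\phi$
has values in $\Z^2$.

\begin{Lem}
\label{lem:peel}
Let $v$ be a vertex of a covering of $X$. Consider a set of cells through $v$
all of whose corners at $v$ are $(n,\eta)$-tops, for one $n$. These cells can
be numbered $c_1,\dots,c_r$, and edges $e_1,\dots,e_r$ at $v$ can be chosen,
so that $e_i$ is traversed exactly once by $c_i$ and not by
$c_1,\dots,c_{i-1}$. The half-edges at $v$ of the remaining edges lie in
distinct components of the forest formed by these corners.
\end{Lem}
\begin{proof}
A leaf of the forest belongs to an edge which is traversed exactly once by the
given cells together. Call this edge $e_r$ and its cell $c_r$, delete the
leaf, and repeat. Each cell has just one corner at $v$, so at the end only one
half-edge of each component has not been deleted.
\end{proof}

Let $n$ be parallel to an integer vector, so that heights form a discrete set,
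and let $Y$ be a covering of $X$ to which the height descends. For an interval
$I$ let $Y_I$ be the full subcomplex on the vertices with height in $I$.

\begin{Lem}
\label{lem:morse}
If $I\subseteq J$, then up to homotopy $Y_J$ is obtained from $Y_I$ by
attaching vertices and edges. In particular all components of $Y_J$ have free
fundamental groups, in which those of the components of $Y_I$ embed as a
system of free factors.
\end{Lem}
\begin{proof}
Add the vertices above $I$ one at a time, in a well-order compatible with the
height. The cells completed by a new vertex have $n$-tops there, so by
Lemma~\ref{lem:peel} they can be collapsed through new edges. Then add the
vertices below $I$, using $-n$. If $I$ is empty, start at any level in $J$.
\end{proof}

Let $X'$ be the possibly disconnected $\Z^2$-cover defined by $\phi$. Its
vertices are the pairs $(v,u)$ with $v$ a vertex of $X$ and $u\in\Z^2$. For a
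field $k$ put $\Lambda=k[\Z^2]$, with monomials $t^u$, and
\[
W=C_1(X';k)/\partial C_2(X';k).
\]
This is a finitely generated $\Lambda$-module containing $H_1(X';k)$. For an
irreducible $\pi\in\Lambda$ let $L_\pi$ be the field of fractions of
$\Lambda/\pi$. We regard closed paths in $X$ as chains in $X'$ by choosing
lifts. A closed path $\gamma$ with $(\phi(\gamma)|n)=0$ has $n$-tops, defined
as for cells.

\begin{Lem}
\label{lem:linear}
\begin{enumerate}
\item The module $W$ is torsion-free.
\item Let $u\in\Z^2$ be primitive, $\pi=t^u-1$ and $n\perp u$. Let
$\gamma_1,\dots,\gamma_r$ be closed paths with $\phi(\gamma_i)\in\Z u$.
Suppose that for each $i$ there is a vertex of $X$ at which the $n$-tops of
the cells and of $\gamma_1,\dots,\gamma_r$ form a forest containing a top of
$\gamma_i$. Then the $\gamma_i$ and the boundaries of the cells of $X$ are
linearly independent in $C_1(X';k)\otimes L_\pi$.
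\end{enumerate}
\end{Lem}
\begin{proof}
For any irreducible $\pi$, the field $L_\pi$ is a function field in one
variable generated by monomials. So it has a real valuation $\nu$, trivial on
$k$, with $\nu(t^b)=-(b|n)$ for some unit vector $n$. In the situation of (2)
we can take the given $n$.

Consider a non-trivial relation $\sum a_\sigma\sigma=0$ over $L_\pi$, where
$\sigma$ runs over the cell boundaries and, in case (2), the $\gamma_i$. Give
a corner of $\sigma$ at $(v,b)$ the weight $a_\sigma t^b$. This is well
defined at the base point of $\gamma_i$, since $t^{\phi(\gamma_i)}=1$ in
$L_\pi$. The relation says that for each half-edge of $X$ the weights of the
adjacent corners, with suitable signs, add up to zero.

The corners whose weights have least valuation are exactly the $n$-tops of a
non-empty set of the $\sigma$. By the hypotheses there is a vertex at which
they form a non-empty forest. At a leaf of this forest the signed sum has a
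unique term of least valuation, which is a contradiction.

This proves (2). It also shows that $\partial$ is injective on
$C_2(X';k)/\pi$ for every irreducible $\pi$. Thus $\pi\gamma=\partial c$
implies that $\pi$ divides $c$ and that $\gamma$ is a boundary, which gives
(1).
\end{proof}

Note that for a homomorphism $\lambda\colon W\to\Lambda$, the coefficient of
a fixed monomial in $\lambda$ is a finitely supported cocycle on $X'$.

\begin{Lem}
\label{lem:residual}
\begin{enumerate}
\item The group $N$ is torsion-free and residually $p$.
\item If $1\neq g\in\ker\phi$, then $g$ lies in an open subgroup $N_1$ such
that some finitely supported rational cocycle on $\tX/(N_1\cap\ker\phi)$ does
not vanish on $g$.
\item Every $g\neq 1$ lies in an open subgroup in whose first rational
homology it is non-zero.
\end{enumerate}
\end{Lem}
\begin{proof}
By Lemma~\ref{lem:morse} the group $\ker\phi$ is free, so $N$ is torsion-free.
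Put $N_0=N$, $N_{i+1}=[N_i,N_i]N_i^p$ and $K_i=N_i\cap\ker\phi$. Let $X_i$ be
the cover belonging to $N_i$, and $W_i$ its module. The intersection $K$ of
all open subgroups lies in $\ker\phi$, so $K=\bigcap K_i$.

Suppose $K\neq 1$, and let $\ker\phi$ act freely on a tree $T$. An embedded
cycle in $T/K$ stays embedded in $T/K_i$ for large $i$. Hence some $g\in K$ is
non-zero in $H_1(K_i;\Fp)$, and so in $W_i$ for $k=\Fp$. If $I$ is the
augmentation ideal, then $\bigcap_m I^mW_i=0$ by Lemma~\ref{lem:linear} and
Krull's intersection theorem. For $m$ a power of $p$ we have
$t^{mu}-1\in I^m$. So for large such $m$ the element $g$ is non-zero in
$H_1(X_i'/m\Z^2;\Fp)$. The components of $X_i'/m\Z^2$ belong to an open
subgroup of $N$, and this contradicts $g\in K$. We have proved (1).

For (2) choose $i$ with $g\in N_i\setminus N_{i+1}$. Then $g$ is non-zero in
the free abelian group $H_1(K_i;\Z)$, hence in $W_i$ for $k=\Q$. As $W_i$ is
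torsion-free, there is $\lambda\colon W_i\to\Lambda$ with $\lambda(g)\neq0$,
and one of its coefficients is the required cocycle.

Part (3) is clear if $\phi(g)\neq 0$. Otherwise $\lambda(g)$ stays non-zero in
$\Q[\Z^2/m\Z^2]$ for large powers $m$ of $p$, so $g$ is non-zero in
$H_1(X_i'/m\Z^2;\Q)$.
\end{proof}

If $N$ is open in $\Gamma$, then each open subgroup of $N$ contains an open
subgroup of $\Gamma$, namely its core. So the first assertion of
Theorem~\ref{thm:step} follows. From now on $N$ is also hyperbolic, so that
centralizers of non-trivial elements are cyclic.

\begin{Lem}
\label{lem:sink}
Let $z\in N$, $\phi(z)\neq0$ and $n\perp\phi(z)$. The maximal heights of the
closed paths representing $z$ in $\tX/\langle z\rangle$ are bounded below.
\end{Lem}
\begin{proof}
Put $h=(\phi|n)\colon N\to\mathbb{R}$. If $h=0$, all heights are bounded.
Otherwise let $Y=\tX/\ker h$, and pick $g\in N$ with $h(g)>0$. Say that an
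element of $\ker h$ \emph{sinks} if it is freely homotopic in $Y$ into
$Y_{\leq s}$ for every $s$. No non-trivial element of $\ker\phi$ sinks.
Indeed, the homotopies would lift to the cover in Lemma~\ref{lem:residual}(2)
and move the element off the support of the cocycle.

Suppose that $z$ sinks. Choose $b$ so large that $z$ is represented in the
finite complex $S=Y_{[-b,b]}$ and that $Y=Y_{\leq b}\cup Y_{\geq -b}$. By
Lemma~\ref{lem:morse} this describes $\pi_1Y$ as a bipartite graph of groups,
whose edge groups come from the components of $S$. For $j\geq0$ the element
$z_j=g^jzg^{-j}$ sinks and is represented in $Y_{\geq -b}$. It therefore fixes
vertices of both types in the Bass--Serre tree. So it fixes an edge, and is
represented in $S$.

By Lemma~\ref{lem:morse} and the Kurosh subgroup theorem, the loops in $S$
which are homotopic into $Y_{\leq s}$ are those carried by a finite system
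$\mathcal{F}_s$ of non-trivial free factors of the fundamental groups of the
components of $S$. These systems descend as $s\to-\infty$. Each proper step
decreases $\sum_{V\in\mathcal{F}_s}(2d(V)-1)$, so they stabilize.

All elements of a factor $V$ in the final system sink. Hence $\phi$ is
injective on the free group $V$, and $V$ is cyclic. It follows that $S$
carries only finitely many sinking conjugacy classes with a given value of
$\phi$. So $z_j$ and $z_l$ are conjugate in $\ker h$ for some $j\neq l$. Then
$z$ commutes with an element outside $\ker h$. This is impossible, since
$h(z)=0$ and the centralizer of $z$ is cyclic.
\end{proof}

If $\phi(z)\neq 0$, put $n_z=-i\phi(z)/|\phi(z)|$. A \emph{line} for $z$ is
the bi-infinite lift to $\tX$ of a closed path representing $z$ in
$\tX/\langle z\rangle$. Its \emph{tops} are its $n_z$-tops. We call the line
\emph{taut} if its tops lie at distinct vertices, and each of them joins two
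different components of the forest of $n_z$-tops of cells at its vertex.

\begin{Lem}
\label{lem:taut}
Suppose that $\phi(z)\neq0$ and that distinct vertices on a common edge or
cell of $\tX$ have distinct heights in the direction $n_z$. Then $z$ has a
taut line.
\end{Lem}
\begin{proof}
Let $Y=\tX/\langle z\rangle$. By Lemma~\ref{lem:sink} there is a least $s$
such that a component $C$ of $Y_{\leq s}$ carries $z$. By
Lemma~\ref{lem:morse} we have $\pi_1C=\langle z\rangle$. The components of
$Y_{<s}$ in $C$ carry proper free factors of this group, so they are simply
connected.

The cells of $C$ through a vertex of height $s$ are exactly the cells having
an $n_z$-top there. Collapse them as in Lemma~\ref{lem:peel}, and contract the
components of $Y_{<s}$. We obtain a graph with fundamental group
$\langle z\rangle$. Lift its embedded cycle to a closed path in $C$. This path
visits each vertex of height $s$ at most once, and does so along two different
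half-edges which survived the collapse. By Lemma~\ref{lem:peel} the
corresponding line is taut.
\end{proof}

Now let $\Gamma$ and $E$ be as in Theorem~\ref{thm:step}. The group $E\cap N$
is infinite cyclic. Let $\cZ$ be the set of $\Gamma$-conjugates of its two
generators. It is a finite union of $N$-conjugacy classes. For $y\in\cZ$ the
group $\langle y\rangle$ is the centralizer of $y$ in $N$, so it is closed in
the pro-$p$ topology.

We may replace $N$ by a smaller open subgroup of $\Gamma$. This leaves $\tX$
unchanged and replaces the elements of $\cZ$ by powers. It preserves
non-vanishing and linear independence of such elements in rational homology.
We may also perturb $\phi$ by a small rational cocycle and rescale. We proceed
in four steps.

\medskip\noindent\emph{Step 1: taut lines.}
By Lemma~\ref{lem:residual} we can shrink $N$ so that every $y\in\cZ$ is
non-zero in $H_1(N;\Q)$, and distinct vertices on a common edge or cell of
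$\tX$ have distinct images in $X$. Perturb $\phi$ so that $\phi(y)\neq0$ for
all $y\in\cZ$. Then add the coboundary of a small generic function on the
vertices of $X$. This does not change the finitely many directions $n_y$, and
ensures the hypothesis of Lemma~\ref{lem:taut} for each of them. Choose taut
lines $\ell_y$ with $\ell_{gyg^{-1}}=g\ell_y$ for $g\in N$. Only finitely many
of them pass through any vertex.

\medskip\noindent\emph{Step 2: separating the directions.}
We arrange the following.
\begin{quote}
$(*)$ For each vertex $v$ of $\tX$ and each $n$, at most one corner at $v$ is
a top of a line $\ell_y$ with $n_y=n$. Together with the $n$-tops of cells at
$v$ it forms a forest.
\end{quote}
By tautness, $(*)$ can fail only because of pairs $y\neq y'$ with
$n_y=n_{y'}$ whose lines have tops at a common vertex. There are finitely many
such pairs up to conjugation by $N$. Fix one of them.

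Since $y'\neq y^{\pm1}$, we have $\langle y\rangle\cap\langle y'\rangle=1$. So
the two lines share only finitely many vertices, and each has a top at a
vertex which is not on the other. As $\langle y\rangle$ and
$\langle y'\rangle$ are closed, this persists in $\tX/N_1$ for a small open
$N_1$. More precisely, let $\gamma$ and $\gamma'$ be the closed paths which
the two lines give in $\tX/N_1$, representing generators of
$\langle y\rangle\cap N_1$ and $\langle y'\rangle\cap N_1$. Then each of them
has a top at a vertex carrying no other top of $\gamma$ or $\gamma'$.

Hence Lemma~\ref{lem:linear}(2) applies to $\gamma,\gamma'$ in $\tX/N_1$, with
$k=\Q$. Here $\Lambda/\pi$ is a Laurent polynomial ring in one variable. The
linear independence survives when the variable is specialized to a root of
unity of large $p$-power order. It follows that $\gamma$ and $\gamma'$ lift to
linearly independent rational homology classes in the corresponding cyclic
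cover.

So after shrinking $N$ each of our pairs is linearly independent in
$H_1(N;\Q)$. A generic perturbation of $\phi$ now makes $n_y\neq n_{y'}$ for
these pairs. If it is small enough, the new tops of $\ell_y$ and the new
$n_y$-tops of cells are among the old ones. Thus the lines remain taut and
$(*)$ holds. We can also assume that both coordinates of every $\phi(y)$ are
non-zero.

\medskip\noindent\emph{Step 3: a cocycle supported in a square.}
Let $D$ bound the diameter of $f$ on every edge and cell. For a large power
$m$ of $p$ consider the finite cover $X'/m\Z^2$. Each of its vertices $v$ has
a position $P(v)$ in the square $[0,m)^2$. Let $\gamma_y$ be the closed path
in $X$ covered by $\ell_y$. We claim that there is an integer cocycle $\psi$
on $X'/m\Z^2$ which is non-zero on every closed lift of a power of a
$\gamma_y$, and is supported at distance more than $3D$ from the boundary of
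the square.

Let $u$ be a primitive vector parallel to $\phi(y)$, and put $\pi=t^u-1$ and
$k=\Q$. By $(*)$ and Lemma~\ref{lem:linear}(2), the path $\gamma_y$ is
non-zero in $W\otimes L_\pi$. The localization of $W$ at $\pi$ is
torsion-free over a discrete valuation ring, hence free. Clearing
denominators, we find $\lambda\colon W\to\Lambda$ with
$\lambda(\gamma_y)\notin\pi\Lambda$.

Let $\gamma$ be a closed lift of $\gamma_y^o$, where $o$ is the order of
$\phi(y)$ modulo $m$. As a chain,
$\gamma=t^b\sum_{j<o}t^{j\phi(y)}\gamma_y$ for some $b$. The image of
$\lambda(\gamma)$ in $\Q[\Z^2/(m\Z^2+\Z u)]$ is $o\,t^b\lambda(\gamma_y)$,
which is non-zero for large $m$. So a coefficient of $\lambda$ modulo $m\Z^2$
is a cocycle $\psi_\gamma$ with $\psi_\gamma(\gamma)\neq0$. Its support lies
over a subset of the torus of diameter bounded independently of $m$.

Translation by $j\phi(y)$ preserves $\gamma$. As both coordinates of $\phi(y)$
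are non-zero, only boundedly many residues $j$ modulo $m$ bring the support
within $3D$ of the boundary of the square. For large $m$ we can therefore
translate $\psi_\gamma$ away from the boundary. A multiple of a generic
rational combination of the finitely many $\psi_\gamma$ proves the claim.

\medskip\noindent\emph{Step 4: bending the lines into circles.}
Take a component of $X'/m\Z^2$, with fundamental group $N_2$. For an edge $e$
from $a$ to $b$ put $s(e)=P(a)+\phi(e)-P(b)$. This is a cocycle, and it is
supported within $D$ of the boundary of the square. No edge lies in the
supports of both $s$ and $\psi$, and no cell meets both. Hence, for real
$\theta$, the isometries
\[
g_\theta(e)\colon\xi\mapsto \exp(i\theta\psi(e))\,\xi+s(e)
\]
of $\C$ are inverted when $e$ is reversed, and have trivial product around
each cell. They define a homomorphism $\rho_\theta$ from $N_2$ to the isometry
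group of $\C$, and $\rho_\theta(g)$ has rotation angle $\theta\psi(g)$.

If the path $e_1\cdots e_r$ leads from the base point of $\tX$ to $v$, put
\[
f_\theta(v)=g_\theta(e_1)\cdots g_\theta(e_r)(P(v)).
\]
Then $f_\theta$ is $\rho_\theta$-equivariant. As $\theta\to0$ it converges
pointwise to $f_0$, which is $f$ up to a constant. Let $\cZ^+$ consist of
those $y\in\cZ$ for which $\psi$ is positive on the positive powers of $y$ in
$N_2$. This set contains exactly one of $y^{\pm1}$ and is invariant under
conjugation by $N_2$.

For a vertex $v$ of $\tX$ and a unit vector $n$, consider the corners at $v$
of cells and of lines $\ell_y$, $y\in\cZ^+$, at which $(f_\theta|n)$ attains
its maximum on the cell or line. We claim that for $\theta=2\pi/p^l$ with $l$
large, these corners always form a forest, at most one of them belongs to a
line, and the others project to distinct cells of $X$.

Suppose not. By equivariance and compactness there are sequences $\theta\to0$
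and $n_\theta\to n$ for which one fixed set of corners at one fixed vertex $v$
violates the claim. The corners of cells in this set are $n$-tops for $\phi$.
A corner of $\ell_y$ in this set maximizes $(f|n)$ on $\ell_y$, so
$n=\pm n_y$.

To find the sign, let $y^o\in N_2$ with $o>0$. Then $\rho_\theta(y^o)$ is a
rotation through the angle $\alpha=\theta\psi(y^o)>0$, and its centre
$c_\theta=\rho_\theta(y^o)(0)/(1-e^{i\alpha})$ satisfies
$\alpha c_\theta\to i\phi(y^o)$. The centre is the barycentre of the finite
orbit of $f_\theta(v)$, which lies in $f_\theta(\ell_y)$. Therefore
$(c_\theta|n_\theta)\leq(f_\theta(v)|n_\theta)$. Multiplying by $\alpha$ and
passing to the limit gives $(i\phi(y)|n)\leq0$, that is, $n=n_y$. Now the
violation contradicts $(*)$ or the saddle condition for $\phi$, and the claim
follows.

Fix such a $\theta$. Let $M\leq N_2$ be any open subgroup of $\Gamma$ on which
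$\psi$ is divisible by $p^l$. Then $\rho_\theta(M)$ consists of translations,
so $df_\theta$ is a cocycle on $\tX/M$. For $y\in\cZ^+$ the group
$\rho_\theta(\langle y\rangle\cap M)$ consists of translations and has a fixed
point, so it is trivial. Let $X_M$ be obtained from $\tX/M$ by attaching a
\emph{new cell} along $\ell_y/(\langle y\rangle\cap M)$ for each $M$-conjugacy
class in $\cZ^+$. Then $df_\theta$ is a cocycle on $X_M$, and by the claim it
is a saddle cocycle. The $1$-skeleton of the universal cover of $X_M$ is the
Cayley graph of $\Gamma_M$.

It remains to see that $\Gamma_M$ is hyperbolic. This is clear if $\Gamma=E$.
Otherwise $\Gamma$ is hyperbolic relative to $E$. By the Dehn filling theorem
\cite{OsinFill} there is a finite subset of $E\setminus\{1\}$ such that
killing any finite index normal subgroup of $E$ which avoids it gives a
hyperbolic quotient of $\Gamma$. As $\Gamma$ is residually $p$, this applies
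to $E\cap M$ for small $M$. Theorem~\ref{thm:step} is proved.

\section{Proofs of the other statements}

We first turn a saddle cocycle into a treeing. A linear height is not bounded
below, so removing cells from the top need never terminate. The next lemma
provides a substitute which is bounded below. Put
$\Omega=(\Z_p\setminus\Z)^2$. This is a $\Z^2$-invariant subset of full
measure in $\Z_p^2$.

\begin{Lem}
\label{lem:plane}
For every $D>0$ there is a locally constant function
$\tau\colon\Omega\to\mathbb{N}$ with the following property. For each
$\xi\in\Omega$ there is a unit vector $n$ such that $\tau(\xi+u)>\tau(\xi)$
whenever $u\in\Z^2$, $|u|\leq D$ and $(u|n)>2$.
\end{Lem}
\begin{proof}
Let $k=k(\xi)$ be the larger of the $p$-adic valuations of the coordinates of
$\xi$. Let $r(\xi)$ be the least number of unit steps needed to reach a point
with larger $k$ through points with the same $k$. Fixing a coordinate of
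valuation $k$ and increasing the other one shows that $1\leq r(\xi)<p^{k+1}$.
The function $\sigma(\xi)=2p^{k+1}-r(\xi)$ is locally constant and lies
strictly between $p^{k+1}$ and $p^{k+2}$. So every point has a neighbour at
which $\sigma$ is larger.

Put $R=D^2+1$ and
\[
\tau(\xi)=\max\{\sigma(\xi+b): b\in\Z^2,\ |b|\leq R\}.
\]
Passing from a maximizing point to a suitable neighbour gives $b$ with
$\sigma(\xi+b)>\tau(\xi)$ and $R<|b|\leq R+1$. Take $n=b/|b|$. For $u$ as in
the statement we have $|b-u|^2\leq(R+1)^2-4R+D^2\leq R^2$. Hence
$\tau(\xi+u)\geq\sigma(\xi+b)>\tau(\xi)$.
\end{proof}

Let $\Gamma$ and $E$ be as in Theorem~\ref{thm:step}. Fix an open subgroup
$M_0$ such that the conclusions of Step~4 hold for all open $M\leq M_0$.

\begin{Lem}
\label{lem:tree}
The group $\Gamma$ has an open treeing $\Psi$, membership in which depends
only on the label of an arrow and the image of its origin in $\hG_{M_0}$, with
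the following property. For every open $M\leq M_0$ there is a set
$B_M\subseteq\Psi$, defined modulo $M$, such that $\Psi\setminus B_M$ is a
treeing of $\Gamma_M$. Moreover, $|B_M|\to0$ as $M$ shrinks.
\end{Lem}
\begin{proof}
Put $G=\Gamma/M_0$. Choose a $\Z^2$-valued saddle cocycle $\phi$ on $X_{M_0}$,
scaled so that we can take $\eta=2$. Let $D$ bound the diameters of the images
of edges and cells, and take $\tau$ from Lemma~\ref{lem:plane}. Consider the
covering of $X_{M_0}$ with vertex set $G\times\Omega$ in which an edge $e$
from $a$ to $b$ lifts to an edge from $(a,\xi)$ to $(b,\xi+\phi(e))$.

Rank its vertices first by $\tau$, and then by a numbering of the finite set
$G\times(\Z/p^l)^2$, where $p^l>D$. The ranks are well-ordered, and distinct
vertices of a cell have distinct ranks. Consider the cells whose vertex of
highest rank is $v$. By Lemma~\ref{lem:plane} their corners at $v$ are
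$(n,2)$-tops for one $n$. Number them and assign an edge $e_c$ to each such
cell $c$ as in Lemma~\ref{lem:peel}, by a rule depending only on the images of
these corners in $X_{M_0}$. These choices are locally constant. Order the
cells by their highest rank and then by their number. This order is
well-founded, and
\begin{quote}
$(**)$ the cell $c$ traverses $e_c$ exactly once, and every other cell
traversing $e_c$ comes after $c$.
\end{quote}
A complex with this property is built by elementary expansions from the graph
formed by the edges other than the $e_c$. So it is homotopy equivalent to that
graph.

Following edges gives a right action of $\Gamma_{M_0}$ on $G\times\Z_p^2$. It
is an inverse limit of actions of finite $p$-groups, so it extends
continuously to $\hG_{M_0}$. By Fubini's theorem we can choose $\xi_0$ such
that the orbit map $\omega\mapsto(1,\xi_0)\omega$ sends almost every $\omega$
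into $G\times\Omega$. Let $\Psi_1$ consist of the arrows $(\omega,x_i)$ which
it sends to edges other than the $e_c$. After a change on a null set, $\Psi_1$
is open. For each new cell of $X_{M_0}$ choose a starting corner, at $a\in G$
say, and let $w$ be the boundary word. Let $\Psi_2$ consist of all resulting
arrows $(\omega,w)$ with $\omega$ over $a$. Put $\Psi=\Psi_1\sqcup\Psi_2$.

Identify a typical coset $\omega\Gamma$ with the vertex set of $\tX$,
compatibly with the maps to $G$. Add to $\tX$ the arrows of $\Psi_2$ as edges,
and join each of them by a cell to the path which it abbreviates. The resulting
complex is simply connected. By unique path lifting it inherits $(**)$, and
the remaining graph is $\Psi$. Thus $\Psi$ is a treeing of $\Gamma$.

The same argument on a typical coset of $\Gamma_M$ in $\hG_M$ shows that
$\Psi$ is there a connected graph, with fundamental group the kernel of
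$\Gamma\to\Gamma_M$. Each word $w$ above generates a conjugate of
$E\cap M_0$. So it has order $\mu=(E\cap M_0:E\cap M)$ both in $\Gamma/M$ and
in $\Gamma_M$. Hence $\Psi_2$ splits into edge-disjoint cycles of length
$\mu$, and these cycles normally generate the fundamental group. Choose one
arrow from each of the cycles over $\Gamma/M$, and let $B_M$ be the preimage.
Deleting $B_M$ leaves a tree, and $|B_M|=|\Psi_2|/\mu\to0$.
\end{proof}

We shall use the following approximation. Let $\Phi$ be an open treeing and
$C$ a compact open set of arrows. Almost every arrow of $C$ is a product of
arrows of $\Phi$ and their inverses. There are countably many possible
expressions, and each is valid on an open set. So, after removing a set of
arbitrarily small measure from $C$, we are left with a compact open set whose
arrows are given by finitely many expressions in a compact open subset $\Phi'$
of $\Phi$, each expression being used on a compact open set. By invariance of
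Haar measure there is then a constant $L\geq 1$ such that deleting a set of
measure $\delta$ from $\Phi'$ destroys the expressions of a set of measure at
most $L\delta$.

\medskip
We now prove Proposition~\ref{prop:transfer}. Let $\Phi\supseteq A$ be the
given treeing, and take $\Psi$ from Lemma~\ref{lem:tree}. Express all of $A$,
except a set of measure less than $\delta/3$, in a compact open
$\Psi'\subseteq\Psi$, with constant $L$. Then express a compact open
$\Psi''\subseteq\Psi'$ with $|\Psi'\setminus\Psi''|<\delta/(3L)$ in a compact
open set $\Phi'$ with $A\subseteq\Phi'\subseteq\Phi$. Let $M$ be so small that
all these sets and expressions are defined modulo $M$, and that
$|B_M|<\delta/(3L)$. Put $C=\Psi''\setminus B_M$, and let $A'$ consist of the
arrows of $A$ whose expressions use only $C$. Then $|A\setminus A'|<\delta$.

Regard $A'$, $C$ and $\Phi'$ as finite subsets of the groupoid with objects
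$V=\Gamma/M$ and arrows $V\times\Gamma$. Both $C$ and $\Phi'$ generate their
subgroupoids freely, since a relation would produce cycles in $\Psi$ or $\Phi$
on a set of positive measure. Moreover,
\[
A'\subseteq\langle C\rangle\subseteq\langle\Phi'\rangle
\quad\text{and}\quad A'\subseteq\Phi'.
\]
It follows that $A'$ extends to a free basis of $\langle C\rangle$. Indeed,
write the elements of $C$ as paths in the graph $\Phi'$ and fold. This gives a
finite graph immersed in $\Phi'$ and containing a copy of $V$, such that
$\langle C\rangle$ consists of the reduced paths with both ends in $V$. Each
element of $A'$ is a single edge with both ends in $V$. Choose a spanning
forest each of whose trees contains exactly one point of $V$. The edges
outside this forest give a finite free basis $C^*\supseteq A'$.

The bases $C$ and $C^*$ are related by mutually inverse substitutions, which
lift to every coset of $\Gamma_M$. So replacing $C$ by $C^*$ in the treeing
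$\Psi\setminus B_M$ of $\Gamma_M$ gives again a treeing. It is open and
contains $A'$. This proves Proposition~\ref{prop:transfer}.

\medskip
We turn to Theorem~\ref{thm:main}. Enumerate the finite subsets of $F$ as
$T_1,T_2,\dots$. We construct admissible groups
$F=\Gamma_0\to\Gamma_1\to\cdots$ which map compatibly onto $Q$, together with
compact open subsets $A_j$ of open treeings of $\Gamma_j$. We start with the
set $A_0$ of all arrows $(\omega,x_i)$. Whenever new arrows are introduced, we
lift their labels to $F$ and keep these lifts.

Suppose that $\Gamma_{j-1}$ and $A_{j-1}$ are given. The subgroup $H_j$ of the
hyperbolic group $\Gamma_{j-1}$ generated by $T_j$ is finite, infinite
virtually cyclic, or contains a non-abelian free group. In the last case
choose $u_j,v_j\in\langle T_j\rangle$ which freely generate a free subgroup of
$\Gamma_{j-1}$. Enlarge $A_{j-1}$ inside its treeing to a compact open set
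$A_j^*$ in which all arrows with labels $x_1,\dots,x_d$, and $u_j,v_j$ if they
are defined, can be expressed, except for a set of measure $4^{-j}$. Let $L_j$
be the constant belonging to these expressions, and put
\[
\delta_j=2^{-j}\min\{\epsilon,\ 4^{-1}/L_1,\ \dots,\ 4^{-j}/L_j\}.
\]
Choose an open subgroup $M_j$ of $\Gamma_{j-1}$ modulo which $A_j^*$ and the
expressions are defined. We require that it lies in the images of the earlier
$M_i$ and contains no non-trivial element of length at most $j$.

If $H_j$ is infinite virtually cyclic, let $E$ be the maximal virtually cyclic
subgroup containing it. Take $M_j$ so small that Theorem~\ref{thm:step}
applies, that Proposition~\ref{prop:transfer} applies to $A_j^*$ and
$\delta_j$, and that $E\cap M_j$ maps trivially to $Q$. The last condition can
be met because $E\cap M_j$ is generated by an arbitrarily high $p$-power of a
fixed element. Put $\Gamma_j=(\Gamma_{j-1})_{M_j}$, and let
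$A_j\subseteq A_j^*$ be the set given by the proposition. The image of $H_j$
in $\Gamma_j$ is then finite. In the other two cases put
$\Gamma_j=\Gamma_{j-1}$ and $A_j=A_j^*$.

Let $\Gamma$ be the direct limit. It maps onto $Q$. Every element of $F$ has
finite order in some $\Gamma_j$, and this order is a power of $p$, since
$\Gamma_j$ is residually $p$. So $\Gamma$ is a $p$-group. Each
$\Gamma_{j-1}/M_j$ is a quotient of $\Gamma$ in which all non-trivial elements
of length at most $j$ survive. So $\Gamma$ is residually finite, and $\hG$ is
its profinite completion.

We can view all the sets $A_j$ and $A_j^*$ in $\hG\times F$. Put
$P_j=\bigcap_{k\geq j}A_k$ and $\Phi=\bigcup_jP_j$. Then
\[
|A_j^*\setminus P_j|\leq\sum_{k\geq j}\delta_k\leq\min\{\epsilon,4^{-j}/L_j\}.
\]
Thus the arrows considered at stage $j$ are expressed in $P_j$, except for a
set of measure $2\cdot4^{-j}$. Letting $j\to\infty$, we see that $\Phi$
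connects almost every coset of $\Gamma$. A non-empty reduced closed path in
$\Phi$ would lie in $A_k$ and have trivial label in $\Gamma_k$ for large $k$.
This is impossible, because $A_k$ is a compact open part of a treeing of
$\Gamma_k$. Hence $\Phi$ is a treeing of $\Gamma$. Since $A_0\subseteq A_1^*$,
we have $|A_0\setminus\Phi|\leq\epsilon$, which proves (1). In particular
$|\Phi|\geq d-\epsilon>1$, so $\Gamma$ is infinite.

For (2) and (3) we use the following results on probability measure preserving
equivalence relations with countable classes. The cost of such a relation is
the infimum of the measures of the sets of arrows which generate it.
\begin{enumerate}
\item[(a)] The measure of a treeing equals the cost. Subrelations of treeable
or hyperfinite relations are treeable or hyperfinite, respectively. A
hyperfinite relation has cost at most $1$, and a treeable relation with
infinite classes and cost at most $1$ is hyperfinite \cite{Gab1}.
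\item[(b)] If an infinite group $H$ has a free ergodic treeable action of cost
$c$, then $b_1^{(2)}(H)=c-1$ \cite{Gab2}. If $1<c<\infty$, then $H$ is measure
equivalent to $F_2$ \cite{Hjorth}.
\item[(c)] If $H$ is finitely generated and $(K_i)$ is a descending chain of
finite index normal subgroups with trivial intersection, then the action on
$\varprojlim H/K_i$ has cost $1+\lim(d(K_i)-1)/(H:K_i)$ \cite{AbNi}.
\end{enumerate}

Let $H$ be an infinite subgroup of $\Gamma$ generated by $T_j$. Then $u_j$ and
$v_j$ were defined at stage $j$. The arrows with these labels which are
expressed in $P_j$ have measure at least $2-2\cdot 4^{-j}>1$. They form a
forest. To see this, substitute their expressions into a reduced closed path.
We get a closed path in the tree $\Phi$, whose label is therefore trivial in
$F$. The expressions are identities in $\Gamma_{j-1}$, where $u_j$ and $v_j$
are free, so the original path was empty.

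By (a), the orbit relation of $H$ on $\hG$ is therefore treeable and not
hyperfinite. As an $H$-space, $\hG$ is the product of the closure
$\overline H$ with a space on which $H$ acts trivially. So the free ergodic
action of $H$ on $\overline H$ is treeable and not hyperfinite, and its cost
$c$ satisfies $1<c\leq d(H)$. By (b), $H$ is measure equivalent to $F_2$ and
$b_1^{(2)}(H)=c-1$. By (c) we have $\rg(H)\leq c-1$. Conversely, every finite
index subgroup $K$ satisfies
\[
d(K)-1\geq b_1^{(2)}(K)=(H:K)\,b_1^{(2)}(H).
\]
Hence $\rg(H)=b_1^{(2)}(H)=c-1>0$, which is (3). For $H=\Gamma$ we have
$c=|\Phi|\geq d-\epsilon$, and (2) follows.

\section{Problems}

The loss $\epsilon$ in Theorem~\ref{thm:main} cannot be avoided, as $\Gamma$
is not free. We have not been able to prescribe it exactly, because we have no
control over how small $M$ must be in Theorem~\ref{thm:step}. Without
treeability, the mod-$p$ gradient can be prescribed \cite{Pappas}.

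\begin{Problem}
Is every number in $(0,d-1)$ the rank gradient of a $d$-generated residually
finite $p$-group which has a treeing?
\end{Problem}

By \cite{Hjorth}, the value $1$ would give a $p$-group which is orbit
equivalent to $F_2$, and not only measure equivalent to it.

Our treeings use the finite quotients of $\Gamma$ in an essential way. Free
actions of one group can have different costs \cite{OAI}, so the following
does not seem to be a formality.

\begin{Problem}
Is there a non-amenable torsion group all of whose free probability measure
preserving actions are treeable?
\end{Problem}

Finally, by Zelmanov's theorem the element orders in our groups are unbounded.
This obstruction disappears if one gives up residual finiteness.

\begin{Problem}
Can a group of finite exponent be measure equivalent to $F_2$?
\end{Problem}

\begin{thebibliography}{99}
\bibitem{AbNi} M. Ab\'ert, N. Nikolov, Rank gradient, cost of groups and the
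rank versus Heegaard genus problem, \emph{J. Eur. Math. Soc.} 14 (2012).
\bibitem{Alonso} J. Alonso, Measure free factors of free groups,
\emph{Groups Geom. Dyn.} 8 (2014).
\bibitem{BB} M. Bestvina, N. Brady, Morse theory and finiteness properties of
groups, \emph{Invent. Math.} 129 (1997).
\bibitem{BS} R. Bieri, R. Strebel, Valuations and finitely presented
metabelian groups, \emph{Proc. London Math. Soc.} 41 (1980).
\bibitem{BTW} M. Bridson, M. Tweedale, H. Wilton, Limit groups, positive-genus
towers and measure-equivalence, \emph{Ergodic Theory Dynam. Systems} 27
(2007).
\bibitem{Brown} K. S. Brown, Trees, valuations, and the Bieri--Neumann--Strebel
invariant, \emph{Invent. Math.} 90 (1987).
\bibitem{CGMT} C. Conley, D. Gaboriau, A. Marks, R. Tucker-Drob, One-ended
spanning subforests and treeability of groups, arXiv:2104.07431.
\bibitem{Gab1} D. Gaboriau, Co\^ut des relations d'\'equivalence et des
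groupes, \emph{Invent. Math.} 139 (2000).
\bibitem{Gab2} D. Gaboriau, Invariants $\ell^2$ de relations d'\'equivalence
et de groupes, \emph{Publ. Math. IH\'ES} 95 (2002).
\bibitem{Gab3} D. Gaboriau, Examples of groups that are measure equivalent to
the free group, \emph{Ergodic Theory Dynam. Systems} 25 (2005).
\bibitem{GL} D. Gaboriau, R. Lyons, A measurable-group-theoretic solution to
von Neumann's problem, \emph{Invent. Math.} 177 (2009).
\bibitem{Hjorth} G. Hjorth, A lemma for cost attained, \emph{Ann. Pure Appl.
Logic} 143 (2006).
\bibitem{Jol} P. Jolissaint, Proper cocycles and weak forms of amenability,
\emph{Colloq. Math.} 138 (2015).
\bibitem{KS} S. Kionke, E. Schesler, Hereditarily just-infinite torsion groups
with positive first $\ell^2$-Betti number, arXiv:2401.04542.
\bibitem{Lack} M. Lackenby, Expanders, rank and graphs of groups,
\emph{Israel J. Math.} 146 (2005).
\bibitem{LO} W. L\"uck, D. Osin, Approximating the first $L^2$-Betti number of
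residually finite groups, \emph{J. Topol. Anal.} 3 (2011).
\bibitem{OAI} OpenAI, A group without fixed price, preprint, 2026.
\bibitem{OsinFill} D. Osin, Peripheral fillings of relatively hyperbolic
groups, \emph{Invent. Math.} 167 (2007).
\bibitem{Osin} D. Osin, Rank gradient and torsion groups, \emph{Bull. London
Math. Soc.} 43 (2011).
\bibitem{Pappas} N. Pappas, Arbitrary $p$-gradient values, arXiv:1207.4650.
\bibitem{PW} A. Poulin, K. Wr\'obel, Cost of one-relator groups,
arXiv:2606.23506.
\bibitem{SP} J.-C. Schlage-Puchta, A $p$-group with positive rank gradient,
\emph{J. Group Theory} 15 (2012).
\end{thebibliography}
\end{document}
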